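\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\avg}{avg}

\title[The second boundary value problem]{On the second boundary value problem for Monge--Amp\`ere type flows: necessary and sufficient conditions for smooth solvability}
\author{Claude}
\date{Autonomous unpublished manuscript}

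\begin{document}

\begin{abstract}
The parabolic optimal transport equation with the second boundary condition is considered for a general smooth, twisted and nondegenerate cost. We prove that every $c$-convex initial potential evolves into a solution which is smooth up to the boundary for all positive times if and only if the domains are mutually $c$-convex and the cost satisfies the weak Ma--Trudinger--Wang condition. The solution is unique and converges exponentially, with constants independent of the initial potential. Under the same conditions we prove the global $C^{2,\alpha}$ estimate for the stationary problem, for $C^\alpha$ densities and $C^{1,\alpha}$ domains. Neither uniform convexity nor strict positivity of the curvature is required. As an application we obtain special Lagrangian diffeomorphisms in curved pseudo-Riemannian spaces.
\end{abstract}
\maketitle

\section{Introduction}

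The subject of this paper is the Monge--Amp\`ere type flow
\begin{equation}\label{flow}
\frac{\partial u}{\partial t}=\log\det\big(D^2u-b_{xx}(x,T_u)\big)-\log\frac{|\det b_{xy}(x,T_u)|\,f(x)}{g(T_u)}\quad\text{in }\Omega\times(0,\infty),
\end{equation}
with the second boundary condition
\begin{equation}\label{bc}
T_u(\Omega)=\Omega^*,\qquad t>0,
\end{equation}
and the initial condition
\begin{equation}\label{ic}
u=u_0,\qquad t=0.
\end{equation}
Here $\Omega,\Omega^*\subset\R^n$, $n\ge2$, are bounded domains with closures $X,Y$, and $f,g$ are positive functions on $X,Y$. The cost is $-b$, and $T_u$ is defined by $Du(x)=b_x(x,T_u(x))$. We always assume that $b$ is $C^\infty$ near $X\times Y$ and that, for $(x,y)\in X\times Y$,
\begin{equation}\label{A12}
b_x(x,\cdot)\text{ is injective on }Y,\quad b_y(\cdot,y)\text{ is injective on }X,\quad \det b_{xy}\ne0 .
\end{equation}
A function $u\in C^2(X)$ is \emph{admissible} if $T_u:X\to Y$ is a diffeomorphism and $w:=D^2u-b_{xx}(x,T_u)>0$. A function is \emph{$c$-convex} if it has the form $\max_{y\in Y}(b(\cdot,y)-v(y))$ with $v\in C(Y)$. By a \emph{solution} of \eqref{flow}--\eqref{ic} we mean one in $C(X\times[0,\infty))\cap C^\infty(X\times(0,\infty))$ which is admissible for each $t>0$.

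The problem comes from the search for special Lagrangian graphs with prescribed domain and image. Brendle and Warren \cite{BW} found such graphs in Euclidean space for uniformly convex domains. Huang and Ye \cite{HY} constructed them by flows, for several flat metrics on $\R^n\times\R^n$. The pseudo-Euclidean metric $dx\cdot dy$ leads to \eqref{flow} with $b=x\cdot y$, a flow studied by Schn\"urer and Smoczyk \cite{SS}. By the work of Kim, McCann and Warren \cite{KMW}, a general $b$ corresponds to a curved metric of signature $(n,n)$. The special Lagrangian graphs are then given by the optimal transport problem
\begin{equation}\label{ell}
\det\big(D^2u-b_{xx}(x,T_u)\big)=|\det b_{xy}(x,T_u)|\frac{f(x)}{g(T_u)},\qquad T_u(\Omega)=\Omega^*.
\end{equation}

Two conditions going back to Ma, Trudinger and Wang \cite{MTW,TW} govern this problem. The first is mutual $c$-convexity:
\begin{equation}\tag{C}\label{C}
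b_x(x,Y)\text{ and }b_y(X,y)\text{ are convex for all }x\in X,\ y\in Y.
\end{equation}
For the second, let indices after a comma denote $y$-derivatives, let $(b^{r,s})$ be the inverse of $b_{xy}$, and put
\[
\la\xi,\eta\ra=b_{i,k}\xi^i\eta^k,\qquad
\fS(\xi,\tilde\xi,\eta,\tilde\eta)=(b_{ij,kl}-b_{ij,r}b^{r,s}b_{s,kl})\xi^i\tilde\xi^j\eta^k\tilde\eta^l .
\]
The weak Ma--Trudinger--Wang condition is
\begin{equation}\tag{A3w}\label{A3}
\fS(\xi,\xi,\eta,\eta)\ge0\quad\text{on }X\times Y\text{ whenever }\la\xi,\eta\ra=0.
\end{equation}
The strong condition (A3s) asks for strict inequality when $\xi,\eta\neq0$. Examples in \cite{MTW} and \cite{Lo} show that optimal maps between smooth densities can be discontinuous if \eqref{C} or \eqref{A3} is dropped.

The natural question is whether these two conditions alone give classical solutions up to the boundary. For $b=x\cdot y$ and uniformly convex domains, \eqref{ell} was solved by Caffarelli \cite{Ca} and Urbas \cite{U}. Chen, Liu and Wang \cite{CLW} removed uniform convexity, and Collins and Tong \cite{CT} reached convex $C^{1,\alpha}$ domains. For general costs, Trudinger and Wang \cite{TW} assumed \eqref{A3}, uniformly $c$-convex $C^4$ domains and $C^2$ densities. Hong and Wang \cite{HW} recently treated $c$-convex $C^{1,\alpha}$ domains and H\"older densities under (A3s). For the flow, Kitagawa \cite{K} proved long time existence and convergence under \eqref{A3}, for uniformly $c$-convex domains and smooth admissible initial data. Abedin and Kitagawa \cite{AK} obtained the exponential rate. For closed manifolds see \cite{KSW}.

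Our main results answer the question for both problems.

\begin{theorem}\label{t1}
Let $\partial\Omega,\partial\Omega^*,f,g$ be smooth. Then \eqref{flow}--\eqref{ic} has a solution for every $c$-convex $u_0$ if and only if \eqref{C} and \eqref{A3} hold.

In that case the solution is unique. Put $C_\infty=\log(\int g/\int f)$. There is an admissible solution $u^\infty\in C^\infty(X)$ of \eqref{ell}, with $e^{C_\infty}f$ in place of $f$, such that
\[
\|u(\cdot,t)-C_\infty t-u^\infty\|_{C^k(X)}\le C_ke^{-\lambda t}\qquad(t\ge1,\ k\ge0).
\]
The constants $C_k$ and $\lambda>0$ do not depend on $u_0$.
\end{theorem}

\begin{theorem}\label{t2}
Assume \eqref{C} and \eqref{A3}. Let $0<\alpha<1$, let $\partial\Omega,\partial\Omega^*\in C^{1,\alpha}$, and let $f\in C^\alpha(X)$, $g\in C^\alpha(Y)$ be positive with $\int f=\int g$. Then \eqref{ell} has an admissible solution $u\in C^{2,\alpha}(X)$, unique up to a constant, and
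\[
\|T_u\|_{C^{1,\alpha}(X)}+\|T_u^{-1}\|_{C^{1,\alpha}(Y)}\le C.
\]
Here $C$ depends only on $b,\Omega,\Omega^*,\alpha$ and the $C^\alpha$ norms of $\log f,\log g$. If the domains and densities are smooth, then $u\in C^\infty(X)$.
\end{theorem}

\begin{remark}
Admissible functions are $c$-convex by Lemma \ref{adm}, and so are their uniform limits. Thus the class of initial data in Theorem \ref{t1} cannot be enlarged. In particular $u_0$ need not be differentiable or satisfy \eqref{bc}. We do use more derivatives of the cost than the four which appear in \eqref{A3}.
\end{remark}

Under \eqref{A3} the sections of a potential may, a priori, be so eccentric that the rescaled cost is far from bilinear. The monotonicity formula of \cite{CT} (see also Yuan \cite{Y}, and \cite{HW} for (A3s)) can then not be obtained by perturbation. We use instead the squared geodesic distance of the Kim--McCann metric \cite{KM}. The main point is a Hessian comparison for this function, Lemma \ref{hess}, which is uniform in the eccentricity. For the flow we replace the usual boundary $C^2$ estimates by a H\"older estimate for $u_t$ which needs no bound for $D^2u$.

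The paper is arranged as follows. Section 2 treats short time existence and comparison. Section 3 collects auxiliary facts on sections, and Section 4 proves the monotonicity formula. Theorem \ref{t2} is proved in Section 5 and Theorem \ref{t1} in Section 6. Section 7 gives the geometric application.

\section{The short time existence of the flow}

Unless otherwise stated we assume \eqref{C} and \eqref{A3}. Positive constants $c,C$ depend on $b$, the domains and the stated bounds for the densities. We write $\simeq$ for equality up to such factors. Every statement has a \emph{dual}, obtained by exchanging $x$ and $y$.

One can make $\la\xi,\eta\ra$ vanish by changing $\xi$ by a vector of length at most $C|\la\xi,\eta\ra|/|\eta|$. So \eqref{A3} gives
\begin{equation}\label{Slow}
\fS(\xi,\xi,\eta,\eta)\ge-C|\la\xi,\eta\ra||\xi||\eta|.
\end{equation}
Put $\cA(x,P)=b_{xx}(x,y)$ for $P=b_x(x,y)$. Then $\fS(\xi,\xi,\eta,\eta)$ is the second derivative of $\cA(x,\cdot)(\xi,\xi)$ in the direction $b_{xy}\eta$. Hence, for $P,P'\in b_x(x,Y)$,
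\begin{equation}\label{Alow}
\big[\cA(x,P')-\cA(x,P)-\cA_P(x,P)(P'-P)\big](\xi,\xi)\ge-C|(P'-P)\cdot\xi||\xi|.
\end{equation}
As $\fS$ is a tensor, this holds in any smooth coordinates on $X$.

Let $u$ be admissible and $T=T_u$, so that $w=b_{xy}DT$. For $x\in\partial X$ let $\nu$ be the outer normal and put $\beta=w^{-1}\nu$. Since $T(\partial X)=\partial Y$, the vector $\beta$ is an outer normal of $b_x(x,Y)$ at $Du(x)$. Thus
\begin{equation}\label{beta}
\beta\cdot\nu>0,\qquad \beta\cdot(b_x(x,y)-Du(x))\le0\quad(y\in Y).
\end{equation}
The next lemma uses only the convexity of the sets $b_x(x,Y)$.

\begin{lemma}\label{adm}
For $y\in Y$, the only minimum point of $u-b(\cdot,y)$ on $X$ is $T^{-1}y$. The conjugate $v=\max_X(b(x,\cdot)-u(x))$ is admissible for the dual problem, with map $T^{-1}$. If $u$ solves \eqref{flow}, then $v$ solves the dual flow and $v_t\circ T=-u_t$.
\end{lemma}

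\begin{proof}
At a boundary minimum, $b_x(x,y)-Du(x)=s\nu$ with $s\ge0$, and \eqref{beta} forces $s=0$. So $Du(x)=b_x(x,y)$ at every minimum point, that is, $y=Tx$. It follows that $Dv(y)=b_y(T^{-1}y,y)$, that $v_t\circ T=-u_t$, and that
\begin{equation}\label{wstar}
w^*:=D^2v-b_{yy}=b_{xy}^{T}\,w^{-1}b_{xy}>0 .
\end{equation}
Finally, \eqref{flow} says that $u_t=\log(g(T)|\det DT|/f)$, which gives the dual equation.
\end{proof}

\begin{lemma}\label{comp}
If $u,\tilde u$ are admissible solutions of \eqref{flow}, then $\max_X(u-\tilde u)$ is nonincreasing in $t$.
\end{lemma}

\begin{proof}
A maximum point $x$ of $u-\tilde u$ minimizes $\tilde u-b(\cdot,T_ux)$. So $T_{\tilde u}x=T_ux$ and $Du=D\tilde u$ at $x$. Hence $D^2u\le D^2\tilde u$ there, also when $x\in\partial X$, and $u_t\le\tilde u_t$ at $x$.
\end{proof}

\begin{proposition}\label{short}
For smooth data and a smooth admissible $u_0$, the problem has an admissible solution in $C^{2+\alpha,1+\alpha/2}(X\times[0,t_1])$ for some $t_1>0$. It is smooth for $t>0$.
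\end{proposition}

\begin{proof}
Write \eqref{bc} as $\rho(T_u)=0$ on $\partial X$, with $\rho$ a defining function of $\Omega^*$. The initial function satisfies this condition. The linearization at $u_0$ is uniformly parabolic, with the oblique boundary operator $\partial_\beta$. The inverse function theorem and the linear Schauder theory \cite{Li} therefore give a solution for a short time, as in \cite[Section 2]{HY} and \cite{K}. The map $T_u$ is $C^1$-close to $T_{u_0}$ and sends $\partial X$ to $\partial Y$, so it is a diffeomorphism onto $Y$.
\end{proof}

\section{Preliminary results}

In this section we assume only that $\log f,\log g$ are bounded and $\int f=\int g$. By Kantorovich duality \cite[Theorem 5.10]{V}, there are mutually conjugate functions $u,v$ such that every optimal plan is concentrated on
\[
\Sigma=\{G=0\},\qquad G(x,y)=u(x)+v(y)-b(x,y)\ge0 .
\]
We call $x,y$ \emph{partners} if $(x,y)\in\Sigma$. Every point has a partner. The sections are
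\[
K(y,h)=\{x\in X:G(x,y)\le h\},\qquad K^*(x,h)=\{y\in Y:G(x,y)\le h\}.
\]
We call $x\mapsto b_y(x,y)$ the \emph{$y$-chart}. By \eqref{A12} these charts and their inverses are uniformly smooth near $X$, and $X$ is convex in each of them.

The first three lemmas are boundary versions of familiar facts; compare \cite{Ca,Lo,FKM,GK}, and \cite{OA} for closed manifolds. We prove them in the form needed later.

\begin{lemma}\label{slope}
Let $x_s$, $0\le s\le1$, be a segment of $X$ in the $y_0$-chart, and let $m(s)=G(x_s,y_0)-G(x_s,y)$. If $m(s)>m(0)$, then
\[
m(1)-m(s)\ge e^{-\kappa}\,\frac{1-s}{s}\,(m(s)-m(0)),\qquad \kappa=C|x_1-x_0|.
\]
\end{lemma}

\begin{proof}
Use the $y_0$-chart and subtract $b(\cdot,y_0)$ from $b$. Then $\cA(x,0)=0$ and $\cA_P(x,0)=0$, so \eqref{Alow} gives $m''\ge-\kappa|m'|$. Thus $m'(s_1)>0$ implies $m'\ge e^{-\kappa}m'(s_1)$ on $[s_1,1]$. Now use the mean value theorem.
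\end{proof}

Choose for $y$ a partner of $x_s$. Then $m\le G(\cdot,y_0)$ with equality at $x_s$, and the lemma shows that $K(y_0,h)$ is convex in the $y_0$-chart. If also $(x_0,y_0)\in\Sigma$, it gives
\begin{equation}\label{ray}
G(x_1,y_0)\ge G(x_s,y_0)+e^{-\kappa}\frac{1-s}{s}\big(G(x_s,y_0)+G(x_0,y)\big).
\end{equation}
In particular $G(x_s,y_0)\le CsG(x_1,y_0)$, so the volumes are doubling: $|K(y_0,2h)|\le C|K(y_0,h)|$.

\begin{lemma}\label{quad}
If $G(x_0,y_0)\le h$, then $|K(y_0,h)|\simeq|K^*(x_0,h)|$, and $G\le Ch$ on $K(y_0,h)\times K^*(x_0,h)$.
\end{lemma}

\begin{proof}
Say that $\bar x$ is in the $\tau$-core of a convex body $K$ if $\bar x+\tau(\bar x-K)\subset K$. The copy of $K$ shrunk by the factor $1-\delta$ about its John centre lies in the $\delta/(2n)$-core. For $0<\tau\le1$ we have the following fact.

$(*)$ If $\bar x$ is in the $\tau$-core of $K(y_0,h)$ and $G(\bar x,y)\le h$, then $G(\cdot,y)\le Ch/\tau$ on $K(y_0,h)$.

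Indeed, $m=G(\cdot,y_0)-G(\cdot,y)$ is at most $h$ on the section, and $m(\bar x)\ge-h$. Lemma \ref{slope}, on the segment from $x$ to $\bar x+\tau(\bar x-x)$, gives $m(x)\ge-Ch/\tau$.

Let $E$ be the set of partners of points in the half-size copy of $K(y_0,h)$. Conservation of mass gives $|E|\ge c|K(y_0,h)|$. By $(*)$, $G\le C_1h$ on $K(y_0,h)\times E$. In particular $E\subset K^*(x_0,C_1h)$. Doubling and duality now give the comparison of volumes. So $E$ fills a fixed fraction of $K^*(x_0,C_1h)$, and it contains a point $\bar y$ of the $c$-core of that set. For $x\in K(y_0,h)$ we have $G(x,\bar y)\le C_1h$, and the dual of $(*)$ completes the proof.
\end{proof}

Applying the lemma at $(x,y_0)$ and at $(x_0,y)$, we obtain
\begin{equation}\label{sym}
G(x,y_0)\simeq G(x_0,y)\qquad\text{for }(x,y),(x_0,y_0)\in\Sigma .
\end{equation}

Fix $(x_0,y_0)\in\Sigma$. Let $p$ be the $y_0$-chart centred at $x_0$, and $q$ the $x_0$-chart centred at $y_0$. After a linear change of $p$,
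\[
B(p,q):=b(x,y)-b(x,y_0)-b(x_0,y)+b(x_0,y_0)
\]
satisfies
\begin{equation}\label{Bexp}
B=p\cdot q+O(|p|^2|q|^2),\qquad B_p=q+O(|p||q|^2).
\end{equation}
In these coordinates we write $u(p)=G(x,y_0)$ and $v(q)=G(x_0,y)$, so that $G=u+v-B$. Put $K_h=\{u\le h\}$ and $K_h^*=\{v\le h\}$. Then $|B|\le Ch$ on $K_h\times K_h^*$, and $u\simeq v\simeq B$ on $\Sigma$. All constants below are independent of $(x_0,y_0)$.

\begin{lemma}\label{power}
There is $\gamma\in(0,\frac12]$ such that
\begin{equation}\label{dil}
K_{h'}\subset C(h'/h)^{1-\gamma}K_h\qquad(h\le h').
\end{equation}
For $h\le1$, $K_h$ contains a ball of radius $ch^{1-\gamma}$, and $\diam K_h\le Ch^\gamma$. The set $\Sigma$ is the graph of a bi-H\"older homeomorphism $T:X\to Y$.
\end{lemma}

\begin{proof}
By \eqref{ray} with $s=\frac12$ and \eqref{sym}, $u(p)\ge(2+c)u(p/2)$ when $|p|\le c$. Iteration gives \eqref{dil}. Hence $K_h\supset rX$ with $r=ch^{1-\gamma}$. Given $q\in K_h^*$, choose $p\in rX$ with $|p\cdot q|\ge cr|q|$. By \eqref{Bexp}, $cr|q|\le Ch+Cr^2|q|$, so $|q|\le Ch^\gamma$. The dual statements also hold. The last assertion follows because $G$ is Lipschitz.
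\end{proof}

Thus $u\in C^1$, $Du=B_p(p,Tp)$, and $T(\partial X)=\partial Y$. Let $\|\cdot\|=\|\cdot\|_h$ and $\|\cdot\|^*=\|\cdot\|_h^*$ be the Hilbert norms whose unit balls are translates of the John ellipsoids of $K_h$ and $K_h^*$. With
\[
d=h^\gamma,
\]
their semi-axes lie between $ch/d$ and $Cd$. By \eqref{dil}, the norms at comparable heights are equivalent. \emph{Normalized coordinates} are obtained by dividing the principal coordinates by the semi-axes. Put $\cN_R=\{\|p\|+\|q\|^*\le R\}$.

The Kim--McCann metric $\la dp,dq\ra$ has only two blocks of Christoffel symbols \cite{KM}:
\[
\Gamma^m_{ij}=B^{r,m}B_{ij,r},\qquad \Gamma^{*m}_{kl}=B^{m,s}B_{s,kl}.
\]
For fixed $y$, $\Gamma$ is the flat connection of the $y$-chart. Differentiation gives
\begin{equation}\label{curv}
\fS(\xi,\tilde\xi,\eta,\tilde\eta)=\la\partial_\eta\Gamma(\xi,\tilde\xi),\tilde\eta\ra=\la\tilde\xi,\partial_\xi\Gamma^*(\eta,\tilde\eta)\ra .
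\end{equation}

\begin{lemma}\label{norm}
Given $R$ and $k$, the following hold uniformly for small $h$.

{\rm(i)} In normalized coordinates, $B/h$, $\Gamma$ and $\Gamma^*$ are bounded in $C^k(\cN_R)$.

{\rm(ii)} For $y\in K_h^*$, let $\Phi$ be the $y$-chart, centred at $x_0$ and normalized by $K(y,h)$, as a function of the normalized variable $p$. Then $\Phi$, $D\Phi$ and $(D\Phi)^{-1}$ are bounded on $K_h$.
\end{lemma}

\begin{proof}
Let $F$ be a function whose derivatives of each positive order are $O(h^{-1})$ in the original coordinates. Its normalized derivatives of order $N>1/\gamma$ are $O(h^{-1}d^N)=o(1)$. Since all norms on polynomials of degree less than $N$ are equivalent, a bound for $F$ on $K_h\times K_h^*$ implies a normalized bound in $C^k(\cN_R)$.

This applies to $B/h$. It applies to $\Phi$, because $K_h\subset K(y,Ch)$. Also $|\det D\Phi|\simeq|K_h|/|K(y,h)|\simeq1$ by Lemma \ref{quad}. This proves (ii) and bounds the normalized symbol $\Gamma=(D\Phi)^{-1}D^2\Phi$ on $K_h\times K_h^*$. The same principle now applies to $\Gamma$, and dually to $\Gamma^*$.
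\end{proof}

In particular $u/h$ is uniformly Lipschitz on $K_h$ in normalized coordinates, and
\begin{equation}\label{pair}
|p\cdot q|\le Ch\|p\|\|q\|^*,\qquad\text{so that}\qquad |K_h|^2\simeq|K_h||K_h^*|\le Ch^n.
\end{equation}
The function $u$ is semiconvex. Hence $T\in BV$, and $w=D^2u-B_{pp}=B_{pq}DT$ is a nonnegative matrix of measures in $\Omega$. Let $a,a_*$ be the matrices of the quadratic forms $h\|\cdot\|^2$ and $h(\|\cdot\|^*)^2$. The divergence theorem in normalized coordinates gives
\begin{equation}\label{trace}
\int_{\operatorname{int}K_h}\tr(a^{-1}w)\le C|K_h| .
\end{equation}

\section{A monotonicity formula}

Geodesics $z(t)=(p(t),q(t))$, $0\le t\le1$, solve
\[
p''+\Gamma(p',p')=0,\qquad q''+\Gamma^*(q',q')=0 .
\]
Nearby points are joined by a unique short geodesic. Condition \eqref{A3} is available only on $X\times Y$, so we first locate these curves.

\begin{lemma}\label{geo}
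{\rm(i)} A sufficiently short geodesic with endpoints in $X\times Y$ lies in $X\times Y$.

{\rm(ii)} If the endpoints lie in $\cN_R$ and $h$ is small, then $z$ and $z'$ are bounded by $C(R)$ in normalized coordinates.
\end{lemma}

\begin{proof}
(i) Let $|z'|\le\ell$ and $\rho=\max\{\dist(p,X),\dist(q,Y)\}$. Suppose that $\rho/(2-t^2)$ has a maximum $m>0$ at $t_0$, and say $\rho(t_0)=\dist(p(t_0),X)$. Let $(\bar p,\bar q)\in X\times Y$ be nearest to $z(t_0)$, and let $e$ be the unit vector from $\bar p$ to $p(t_0)$.

Let $\lambda$ be the affine function of the $\bar q$-chart with $\lambda(\bar p)=0$ and $D\lambda(\bar p)=e$. By \eqref{C}, $\lambda\le0$ on $X$. So the signed distance $\delta$ to $\{\lambda=0\}$ satisfies $\delta\le\dist(\cdot,X)$, with equality at $p(t_0)$. On $e^\perp$ we have $D^2\delta(\bar p)=D^2\lambda(\bar p)=e\cdot\Gamma(\bar p,\bar q)$. The geodesic equation therefore gives, at $t_0$,
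\[
(\delta\circ p)''\ge-C\ell\,|(\delta\circ p)'|-C\ell^2\rho .
\]
But $(\delta\circ p)'=-2mt_0$ and $(\delta\circ p)''\le-2m$ there. This is impossible for small $\ell$.

(ii) Order all $2n$ coordinates so that the semi-axes satisfy $r_1\ge\dots\ge r_{2n}$. By the proof of Lemma \ref{norm}, the $i$-th normalized equation is $z_i''=F_i(z,z')+o(1)$ on bounded sets, where $F_i$ is a polynomial of bounded degree with bounded coefficients. Each monomial has at least two factors. Its coefficient is at most $C/r_i$ times the product of the corresponding semi-axes, so it is $O(d)$ if the monomial contains $z_j$ or $z_j'$ with $j\ge i$. We may therefore suppose that $F_i$ involves only indices $j<i$.

We can now choose $R_1,R_2,\dots$ successively so that the integral operator of the two-point boundary value problem preserves the set of curves with $|z_i|,|z_i'|\le R_i$. These curves have Euclidean size $O(d)$, so the operator is a contraction in the Euclidean $C^1$ norm. Its fixed point is the short geodesic.
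\end{proof}

For the short geodesic from $0$ to $z$, define
\[
\sigma(z)=\la p',q'\ra,\qquad Z(z)=p'(1),\qquad Z^*(z)=q'(1).
\]
The function $\sigma$ is the signed squared distance from $0$. The first variation formula is
\begin{equation}\label{first}
d\sigma(\xi,\eta)=\la\xi,Z^*\ra+\la Z,\eta\ra .
\end{equation}
On $\cN_R$ we have $|\sigma|\le Ch$, $|Z-p|\le Cd|p|$ and $\dv_pZ=n+O(d)$.

\begin{lemma}[Hessian comparison]\label{hess}
For small $h$, at points of $\cN_R\cap(X\times Y)$ and for vectors $\eta$ in the $q$-directions,
\[
\la\partial_\eta Z,\eta\ra\le Cd^2h^{-1}\sup_{\|\xi\|\le1}\la\xi,\eta\ra^2 .
\]
\end{lemma}

\begin{proof}
By Lemmas \ref{norm} and \ref{geo}, parallel transport along the geodesic and its inverse are bounded for $\|\cdot\|$, $\|\cdot\|^*$ and the Euclidean norm. We work in a parallel frame, where the pairing is the dot product. For a symmetric matrix $M$ we write $M(\xi)=M\xi\cdot\xi$. We must show that $\la\partial_{\eta_1}Z,\eta_1\ra\le Cd^2a^{-1}(\eta_1)$.

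By \eqref{curv} the Jacobi equations are
\[
\xi''=N\xi-P\eta,\qquad \eta''=N^T\eta-Q\xi,
\]
where
\[
P(\eta)=\fS(p',p',\eta,\eta),\quad Q(\xi)=\fS(\xi,\xi,q',q'),\quad N\xi\cdot\eta=\fS(\xi,p',q',\eta).
\]
Take the solution with $\xi(0)=\xi(1)=0$, $\eta(0)=0$ and $\eta(1)=\eta_1$. Let $\eta_0$ solve $\eta_0''=N^T\eta_0$ with the same boundary values as $\eta$. Integration by parts gives
\begin{equation}\label{index}
\la\partial_{\eta_1}Z,\eta_1\ra=\xi'(1)\cdot\eta_1=-\int_0^1P\eta\cdot\eta_0 .
\end{equation}

\emph{Step 1.} Let $\cG$ be the inverse of $\xi\mapsto-\xi''+N\xi$ with zero boundary values. We claim that $\cG$ is bounded on $L^2$ for each of the three forms $I$, $a$, $a_*^{-1}$.

We have $|N|\le Cd^2$. By the two expressions in \eqref{curv}, $N$ is bounded for $a$ and $N^T$ is bounded for $a_*$. So $N$ is bounded for all three forms. Fix one of them, with semi-axes $r_1\ge\dots\ge r_n$. The entries $N_{ij}r_j/r_i$ are bounded, and they are $O(d^2)$ for $j\ge i$. Replace $r_i$ by $M^ir_i$, with $M$ large and fixed. For small $h$ this gives an equivalent norm in which every $N(t)$ has norm at most $1$. A Neumann series proves the claim. Consequently
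\begin{equation}\label{eta}
\eta-\eta_0=\cG^TQ\,\cG P\eta,\qquad \int_0^1a^{-1}(\eta_0)\le Ca^{-1}(\eta_1).
\end{equation}

\emph{Step 2.} We have $a(p')\le Ch$, $|p'|\le Cd$ and $I\le Cd^2h^{-1}a^{-1}$. By Lemma \ref{geo}(i) we may use \eqref{Slow}, which gives $P\ge-\eps a^{-1}$ with $\eps=Cd^2$. Dually $Q\ge-\eps a_*^{-1}$. Put
\[
P_+=P+2\eps a^{-1},\qquad Q_+=Q+2\eps a_*^{-1}.
\]
These are positive definite, and $\pm P\le P_+$, $\pm Q\le Q_+$. By \eqref{pair}, $a^{-1}\le Ca_*$ and $a_*^{-1}\le Ca$. Estimating $\fS$ once by Lemma \ref{norm} and once in the Euclidean norm, we get
\[
P_+\le Ca_*,\quad P_+\le C\eps(I+a^{-1}),\qquad Q_+\le Ca,\quad Q_+\le C\eps(I+a_*^{-1}).
\]
Let $e\in L^2$ and $\zeta=P_+^{1/2}e$. Split $\zeta=\zeta_1+\zeta_2$ with $\zeta_1=(I+a^{-1})^{-1}\zeta$ and $\zeta_2=a^{-1}\zeta_1$. The bounds for $P_+$ give, pointwise,
\[
|\zeta_1|^2+a(\zeta_2)\le C\eps|e|^2,\qquad a_*^{-1}(\zeta_1)\le2a_*^{-1}(\zeta)+Ca(\zeta_2)\le C|e|^2 .
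\]
Use the second bound for $Q_+$ on $\cG\zeta_1$ and the first on $\cG\zeta_2$. By Step 1, $\int Q_+(\cG\zeta)\le C\eps\int|e|^2$. That is, $Q_+^{1/2}\cG P_+^{1/2}$ has norm at most $C\sqrt\eps$ on $L^2$.

\emph{Step 3.} By Step 2 and \eqref{eta}, $\int P_+(\eta-\eta_0)\le C\eps^2\int P_+(\eta)$. For small $h$ the same holds with $\eta_0$ on the right. Hence
\[
-\int P\eta\cdot\eta_0\le-(1-C\eps)\int P_+(\eta_0)+2\eps\int a^{-1}(\eta_0)\le C\eps\,a^{-1}(\eta_1).
\]
With \eqref{index} this proves the lemma.
\end{proof}

\begin{lemma}\label{sigB}
There is $h_0>0$ such that $B/2\le\sigma\le CB$ on $\Sigma\cap\{B\le h_0\}$.
\end{lemma}

\begin{proof}
Let $z=(p,q)\in\cN_R\cap(X\times Y)$. The segment from $(p,0)$ to $(p,q)$ in the $x$-chart is a geodesic. Its velocity satisfies $\la\cdot,\eta\ra=B_p(p,q)$, and $\|\eta\|^*\le C$ by Lemma \ref{geo}. Along it $\sigma$ starts at $0$, and its second derivative is at most $Cd^2h$ by \eqref{first} and Lemma \ref{hess}. Hence $B_p\cdot Z\le\sigma+Cd^2h$ at $z$. Dually $B_q\cdot Z^*\le\sigma+Cd^2h$.

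Apply both inequalities at the points $z(t)$ of the geodesic from $0$ to $z$. This gives
\[
t\frac{d}{dt}B(z(t))\le2t^2\sigma(z)+Cd^2h .
\]
Integration over $[d,1]$ yields $B(z)\le\sigma(z)+Cdh$. For $z\in\Sigma$ take $h=B(z)$, so that $z\in K_h\times K_h^*$.
\end{proof}

\begin{proposition}\label{shape}
Suppose that $\log f,\log g\in C^\alpha$. Then, for every $\eps>0$ and $h\le1$,
\[
|K_h|\simeq|K_h^*|\simeq h^{n/2},\qquad \diam K_h+\diam K_h^*\le C_\eps h^{1/2-\eps}.
\]
\end{proposition}

\begin{proof}
It suffices to consider $h\le h_1$, with $h_1$ small and fixed. Put $s(p)=\sigma(p,Tp)$, $\phi=(1-s/h)_+^2$ and $\chi=2h^{-1}(1-s/h)_+$. We set $\phi=\chi=0$ where $B(p,Tp)>h_0$ and outside $X$. By Lemma \ref{sigB}, $\phi$ is supported in $K_{2h}$, and $\phi\ge\frac14$ on $K_{ch}$. Define
\[
I(h)=\int\phi\,dp,\qquad J(h)=\int|p|^2\phi\,dp .
\]
Since the sections are convex and contain $0$, we have $I\simeq|K_h|$ and $J\simeq(\diam K_{2h})^2I$. Moreover $hI'=\int\chi s$ and $hJ'=\int|p|^2\chi s$.

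Regard $Z$ as the vector field $Z(p,Tp)$. As $T$ is continuous and of bounded variation, the chain rule \cite[Theorem 3.96]{AFP} and \eqref{first} give, in $\Omega$,
\[
Z\cdot Ds=s\,dp+w(Z,Z),\qquad \dv Z=(n+O(d))\,dp+\tr(Z_qB_{pq}^{-1}w).
\]
By Lemma \ref{hess}, on the support of $\phi$ the last measure is at most $Cd^2\tr(a^{-1}w)$, which is controlled by \eqref{trace}. By Lemma \ref{geo}(i), $Z\cdot\nu\ge0$ on $\partial X$. Let $\omega$ be the density of the absolutely continuous part of $w(Z,Z)$. Then, as measures on $\R^n$,
\begin{equation}\label{div}
\dv(\phi Z)=\big(n\phi-\chi(s+\omega)\big)dp-\mathfrak m+\mathfrak e,\qquad \mathfrak m\ge0,\quad|\mathfrak e|(\R^n)\le CdI .
\end{equation}
Here $\mathfrak m$ collects the boundary flux, the singular part of $\chi w(Z,Z)$ and the favourable part of the trace term. Integration gives
\[
\int\chi(s+\omega)\,dp+\mathfrak m(\R^n)\le(n+Cd)I.
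\]

The dual inequality involves $\omega^*=w^*(Z^*,Z^*)$ and the measure $dq$. On the sections the densities are constant up to factors $1+O(d^\alpha)$. The substitution $q=Tp$ therefore gives
\[
\int\chi(s+\omega^*)\,dp\le(n+Cd^\alpha)I.
\]
The maps $T,T^{-1}$ are differentiable almost everywhere and preserve null sets. So \eqref{wstar} holds almost everywhere, and $\omega\omega^*\ge\la Z,Z^*\ra^2=s^2$. Adding the two inequalities, we obtain the monotonicity formula
\begin{equation}\label{mono}
\frac{4hI'}{I}+\Delta\le2n+Cd^\alpha,\qquad
\Delta:=\frac1I\Big(\int\chi(\omega+\omega^*-2s)+\mathfrak m(\R^n)\Big)\ge0 .
\end{equation}
In particular $\Delta\le C$. We know that $I(h_1)\ge c$, and $I\le Ch^{n/2}$ by \eqref{pair}. Integration of \eqref{mono} thus gives
\[
I(h)\simeq h^{n/2},\qquad \int_0^{h_1}\Delta\,\frac{dh}h\le C.
\]

Next, $(\omega-s)^2\le\omega(\omega+\omega^*-2s)$, so $\int\chi|\omega-s|\le C\sqrt\Delta\,I$. Testing \eqref{div} with $|p|^2$ and using $|Z-p|\le Cd|p|$, we get
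\[
|2hJ'-(n+2)J|\le C(\sqrt\Delta+d)J .
\]
By the Cauchy--Schwarz inequality, $J\le Ch^{(n+2)/2}\exp(C\sqrt{\log(1/h)})$. Dividing by $I$ gives the bound for $\diam K_h$. The bound for $K_h^*$ is dual.
\end{proof}

\section{Proof of Theorem \ref{t2}}

We first give an $\eps$-regularity lemma. It is close to the results of \cite{CF,GO,MO}, and the use of harmonic approximation follows \cite{GO,MO}. Let $H$ be $\R^n$ or $\{x_n\ge0\}$, and put $H_r=H\cap\{|x|<r\}$.

\begin{lemma}\label{epsreg}
There is $\delta_0(n,\alpha)>0$ with the following property. Let $T:H_1\to H$ be continuous and injective, with $T0=0$ and $T(H_1\cap\partial H)\subset\partial H$. Let $u$ and $\hat b$ be $C^1$. Suppose that, for some $\delta\le\delta_0$:

{\rm(a)} $x$ minimizes $u-\hat b(\cdot,Tx)$ on $H_1$, and $|\hat b_x(x,y)-y|\le\delta(|x|+|y|)^{1+\alpha}$;

{\rm(b)} $T$ transports $f$ on $H_1$ to $g$ on $T(H_1)$, where $|f(x)-1|\le\delta|x|^\alpha$ and $|g(y)-1|\le\delta|y|^\alpha$;

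{\rm(c)} $|T-L|\le\frac1{10}$ and $\avg_{H_1}|T-L|^2\le\delta^2$ for a translation $L$ preserving $H$.

Then there is a symmetric matrix $A$, with $\det A=1$ and $|A-I|\le C\delta$, such that for $r\le\frac12$
\[
\avg_{H_r}|Tx-Ax|^2\le C\delta^2r^{2+2\alpha},\qquad \sup_{H_r}|Tx-Ax|\le C(\delta r^\alpha)^{\frac2{n+2}}r .
\]
\end{lemma}

\begin{proof}
We use affine maps $Lx=Ax+l$ with $A$ symmetric, $\det A=1$ and $L(H)=H$. We claim that there are $\vartheta,\kappa,e_0>0$ with the following property. Suppose that (a) and (b) hold with $\delta\le\kappa e$, where $e\le e_0$, and that
\[
|A-I|\le\tfrac1{10},\qquad \sup_{H_1}|T-L|\le\tfrac1{10},\qquad \avg_{H_1}|T-L|^2\le e^2 .
\]
Then there is $L'$, whose coefficients are within $Ce$ of those of $L$, such that
\[
\sup_{H_\vartheta}|T-L'|\le\vartheta/10,\qquad \avg_{H_\vartheta}|T-L'|^2\le\vartheta^{2+2\alpha}e^2.
\]

By (a), $Du=T+O(\kappa e)$ and
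\begin{equation}\label{cvx}
u(x')-u(x)\ge Tx\cdot(x'-x)-C\kappa e|x'-x| .
\end{equation}
Hence $(Tx'-Tx)\cdot(x'-x)\ge-C\kappa e|x'-x|$. Put $S=L^{-1}T$, and let $\ell=|Sx-x|$ for some $x\in H_{3/4}$. If $x'\in H$ is within $c\ell$ of $(x+Sx)/2$, then $A(x'-Sx)\cdot(x'-x)\le-c\ell^2$. So $|Tx'-Lx'|\ge c\ell-C\kappa e$ on a set of measure $c\ell^n$. It follows that
\begin{equation}\label{sup}
\sup_{H_{3/4}}|T-L|\le Ce^{2/(n+2)} .
\end{equation}
By degree theory, after a reflection in the half-space case, $S(H_1)\supset H_{1/2}$. So (b) gives, for $\zeta$ supported in $H_{1/2}$,
\begin{equation}\label{push}
\Big|\int_{H_1}(\zeta\circ S-\zeta)\Big|\le C\kappa e\int_{H_1}|\zeta| .
\end{equation}

Suppose that the claim fails along a sequence with $e,\kappa\to0$ and $A\to A_\infty$. Let $U=u-\frac12Ax\cdot x-l\cdot x$, adjusted to have mean zero. A subsequence of $U/e$ converges to some $\varphi$, weakly in $W^{1,2}(H_1)$ and strongly in $L^2$. Also $(S-\mathrm{id})/e\rightharpoonup A_\infty^{-1}D\varphi$. By \eqref{push}, $\dv(A_\infty^{-1}D\varphi)=0$ in $H_{1/2}$, with $\varphi_n=0$ on $\partial H$.

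Let $\varphi_2$ be the quadratic Taylor polynomial of $\varphi$ at $0$. Let $L'$ be $L+eD\varphi_2$, with its matrix $A'$ multiplied by $1+O(e^2)$ to make the determinant $1$. Then $L'(H)=H$. The corresponding functions $S',U'$ satisfy
\[
\int_{H_{4\vartheta}}U'^2\le C\vartheta^{n+6}e^2+o(e^2),
\]
and, by \eqref{cvx},
\[
U'(S'x)-U'(x)\ge\tfrac12A'(S'x-x)\cdot(S'x-x)-C\kappa e|S'x-x| .
\]
Multiply by $\zeta^2$, where $\zeta$ is a cutoff between $H_\vartheta$ and $H_{2\vartheta}$, and integrate. By \eqref{push} for $S'$ and $\zeta^2U'$, the left side equals $-\int(\zeta^2\circ S'-\zeta^2)\,U'\circ S'+o(e^2)$. Moreover
\[
|\zeta^2\circ S'-\zeta^2|\le C\vartheta^{-1}\zeta|S'x-x|+C\vartheta^{-2}|S'x-x|^2,
\]
and the last term contributes $o(e^2)$ by \eqref{sup}. Therefore
\[
\int_{H_\vartheta}|T-L'|^2\le C\vartheta^{-2}\int_{H_{4\vartheta}}U'^2+o(e^2)\le C\vartheta^{n+4}e^2+o(e^2).
\]
For $\vartheta$ small and fixed, this and \eqref{sup} give a contradiction. The claim is proved.

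Iterate the claim at the scales $\vartheta^j$, with $e_j=\kappa^{-1}\delta\vartheta^{j\alpha}$. The maps $L_j$ satisfy $|A_{j+1}-A_j|+\vartheta^{-j}|l_{j+1}-l_j|\le Ce_j$. Since $T0=0$, we have $l_j\to0$. The lemma follows with $A=\lim A_j$, using \eqref{sup} at each scale.
\end{proof}

\begin{lemma}\label{blow}
Assume the hypotheses of Theorem \ref{t2}, and let $X'\subset\Omega$ be compact. For every $x_0\in\partial X\cup X'$ there are coordinates centred at $x_0$ and $Tx_0$ in which Lemma \ref{epsreg} applies, with $\hat b$ a multiple of $B$. These coordinates and their inverses are bounded in $C^{1,\alpha}$ in terms of $X'$ and the data.
\end{lemma}

\begin{proof}
It suffices to take any sequence of base points and of densities with the given bounds, together with heights $h\to0$, and to find such coordinates with bounds $h^{-1}$ along a subsequence.

By \eqref{pair} and the lower volume bound in Proposition \ref{shape},
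\begin{equation}\label{polar}
\|p\|_h\simeq h^{-1}\sup_{q\in K_h^*}|p\cdot q| .
\end{equation}
So we can choose $p=M\tilde p$, $q=hM^{-T}\tilde q$ such that both sections are normalized up to fixed factors and the two densities agree at $0$. Divide $B,u,v$ by $h$, and divide the densities by their common value at $0$. We have $|M|+h|M^{-1}|\le C_\eps h^{1/2-\eps}$, and we take $\eps<\alpha/6$. Locally uniformly, the rescaled data then behave as follows.
\begin{itemize}
\item $B_p=q+O(h^{1-4\eps})|p||q|^2$, by \eqref{Bexp}.
\item The densities tend to $1$ in $C^\alpha$.
\item For $x_0\in\partial X$, the boundaries are graphs over their tangent planes with $C^{1,\alpha}$ norm $O(h^{\alpha/2-3\eps})$.
\end{itemize}
Along a subsequence, the domains tend to half-spaces $H=\{p\cdot e\ge0\}$, $H^*=\{q\cdot e^*\ge0\}$, or both tend to $\R^n$.

The rescaled $u,v,T,T^{-1}$ are locally uniformly bounded. To see this, return to the unscaled variables and let $h'=B(p,Tp)\ge h$, with $\|p\|_h\le R$. Then $h'$ is small. Lemma \ref{norm} gives $\|p\|_{h'}\ge c$, while \eqref{polar} and the dual of \eqref{dil} give $\|p\|_{h'}\le C(h/h')^\gamma R$. Thus $h'\le C(R)h$, as required.

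Passing to a subsequence, we obtain nonnegative limits $u_\infty,v_\infty$ on $H,H^*$. They vanish at $0$ and are mutually conjugate for $p\cdot q$. The map $Du_\infty$ transports Lebesgue measure on $H$ to Lebesgue measure on $H^*$, and $\{v_\infty\le\frac12\}$ is bounded.

In the boundary case $e\cdot e^*>0$. Otherwise $-te\in H^*$ for all $t>0$, and
\[
v_\infty(-te)=\sup_{p\in H}(-te\cdot p-u_\infty(p))=0,
\]
which contradicts the boundedness. After a further bounded unimodular change of $M$, both tangent half-spaces are $\{x_n\ge0\}$. Then $\partial_nu_\infty\ge0$, so the even extension of $u_\infty$ is convex.

In either case we have a convex function on $\R^n$ whose gradient preserves Lebesgue measure. It is an Alexandrov solution of $\det D^2u_\infty=1$. By the J\"orgens--Calabi--Pogorelov theorem \cite{F}, every entire convex solution of this equation is quadratic. After one more change of $M$, we have $u_\infty=|p|^2/2$ and $v_\infty=|q|^2/2$. Since $u+v=B$ on $\Sigma$, the rescaled maps $T$ tend to the identity locally uniformly.

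Finally, flatten each boundary by subtracting its graph function from the last coordinate. These maps preserve volume, have derivative $I$ at $0$, and tend to the identity in $C^{1,\alpha}$. So (a), (b) and (c) hold with $\delta\to0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t2}.}
By Lemmas \ref{epsreg} and \ref{blow}, for each $x_0\in\partial X$ there is an affine map $L_0x=Tx_0+A_0(x-x_0)$ such that
\begin{equation}\label{camp}
\avg_{X\cap\{|x-x_0|<r\}}|T-L_0|^2\le Cr^{2+2\alpha}.
\end{equation}
Also $|T-L_0|\le C|x-x_0|^{1+2\alpha/(n+2)}$. The matrix $b_{xy}A_0$ is symmetric, with eigenvalues between $c$ and $C$, and $|\det A_0|=f(x_0)/g(Tx_0)$.

Let $x_1\in\Omega$ be at a small distance $\rho$ from $\partial X$, and let $x_0$ be a nearest boundary point. A scalar multiple $A_1$ of $b_{xy}(x_1,Tx_1)^{-1}b_{xy}(x_0,Tx_0)A_0$ has the same properties at $x_1$, and $A_1=A_0+O(\rho^\alpha)$. Put $W=b_{xy}(x_1,Tx_1)A_1$ and use the variables
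\[
x=x_1+c\rho W^{-1/2}\hat x,\qquad y=Tx_1+c\rho A_1W^{-1/2}\hat y.
\]
The estimates at $x_0$ show that Lemma \ref{epsreg} applies with $H=\R^n$ and $\delta=C\rho^\alpha$. This gives \eqref{camp} at $x_1$, with some affine map, for $r\le c\rho$. For larger $r$ we use $L_0$. The remaining points lie in a compact subset of $\Omega$ and are covered by Lemma \ref{blow}.

Campanato's characterization of H\"older spaces gives the bound for $T$ in $C^{1,\alpha}(X)$, and dually for $T^{-1}$. Hence $u\in C^{2,\alpha}(X)$ is admissible and solves \eqref{ell}. By Lemma \ref{adm}, any admissible solution is a Kantorovich potential. Its map therefore has graph $\Sigma$, which gives uniqueness. The equation is now uniformly elliptic, and the boundary condition is oblique by \eqref{beta}. For smooth data, Schauder theory gives $u\in C^\infty(X)$. \qed

\section{Long time existence and convergence}

Now the data are smooth. Replacing $u$ by $u-C_\infty t$, we assume $\int f=\int g$. Let $u$ be a solution from Proposition \ref{short}, on its maximal time interval, and write $\dot u=u_t$. No constant in this section depends on $u_0$.

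The first estimate combines the barrier of Jiang and Trudinger \cite{JT} with a test function familiar from the K\"ahler--Ricci flow \cite{ST}.

\begin{lemma}[$\dot u$-estimate]\label{udot}
We have $|\dot u|\le C(1+t^{-1})$.
\end{lemma}

\begin{proof}
Let $\bar u$ be the smooth solution of \eqref{ell}, with matrix $\bar w\ge cI$, and put $\varphi=\bar u-u$. Since $c$-convex functions are uniformly Lipschitz, we can add a constant to $\bar u$ so that $|\varphi|\le C$ at $t=0$. By Lemma \ref{comp} this bound persists.

The linearized operator is $\cL=w^{ij}(\partial_{ij}-\cA_{ij,P_k}\partial_k)+e^k\partial_k$, where $(w^{ij})=w^{-1}$ and $e$ is bounded. We have $\dot u_t=\cL\dot u$ and $\dot u_\beta=0$. By \eqref{beta}, $\varphi_\beta\le0$. By \eqref{Alow},
\[
\cL\varphi\ge c\tr w^{-1}-C(w^{ij}\varphi_i\varphi_j)^{1/2}(\tr w^{-1})^{1/2}-C_1\ge-kw^{ij}\varphi_i\varphi_j-C_1
\]
for a large constant $k$. Hence $(\partial_t-\cL)e^{k\varphi}\le ke^{k\varphi}(C_1-\dot u)$.

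Choose $M$ with $Mke^{k\varphi}\ge2$, and put $F=t(\dot u-C_1)+Me^{k\varphi}$. Then $F_\beta\le0$, and $(\partial_t-\cL)F<0$ wherever $\dot u>C_1$. At a maximum of $F$ over $X\times[0,t']$ with $t>0$ we have $DF=0$, also on the boundary by obliqueness. So $(\partial_t-\cL)F\ge0$ there, which forces $\dot u\le C_1$ at that point. Thus $F\le C$, and $\dot u\le C_1+C/t$. The lower bound is the dual statement, by Lemma \ref{adm}.
\end{proof}

Put $U=e^{\dot u}$. At each time, $T$ transports $Uf$ to $g$. Differentiating this relation in $t$, with $T_t=b_{xy}^{-1}D\dot u$, we obtain
\begin{equation}\label{heat}
\int_XU_t\,\zeta f\,dx=-\int_Xw^{ij}U_i\zeta_j\,f\,dx\qquad\text{for all Lipschitz }\zeta\text{ on }X .
\end{equation}
When $\dot u$ is bounded, Section 3 applies at each time. We use it to run De Giorgi's method for \eqref{heat} on sections. For interior Sobolev inequalities of a similar kind in the flat case, see \cite{Ma}.

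\begin{lemma}\label{func}
Fix a time at which $|\dot u|\le\Lambda$, a point $y_0\in Y$ and a small $h$. Put $\psi=G(\cdot,y_0)/h$ and $|\nabla\varphi|^2=hw^{ij}\varphi_i\varphi_j$, and take integrals with respect to $f\,dx/|K_h|$. There is a function $V\ge1$ on $K_h$ such that $\int_{K_h}V\le C$ and $|\nabla\psi|^2\le CV$, and
\begin{equation}\label{poinc}
\int_{K_{h/2}}|\varphi-\avg_{K_{h/2}}\varphi|\le C\int_{K_{h/2}}V^{1/2}|\nabla\varphi|
\end{equation}
for Lipschitz functions $\varphi$ on $X$. If $\varphi$ vanishes on $X\setminus K_h$, then also
\begin{gather}
\int V\varphi^2\le\eps\int|\nabla\varphi|^2+C\eps^{-N}\int\varphi^2\qquad(0<\eps\le1),\label{hardy}\\
\Big(\int|\varphi|^{\frac{2n}{n-1}}\Big)^{\frac{n-1}n}\le C\int(|\nabla\varphi|^2+\varphi^2).\label{sob}
\end{gather}
Here $C$ and $N$ depend only on $\Lambda$ and the data.
\end{lemma}

\begin{proof}
Use normalized coordinates based at $(T^{-1}y_0,y_0)$. We first show that $F=Du/h$ is bounded in $C^\gamma(K_h)$. Let $p,p'\in K_h$, let $y,y'$ be their partners, and put $\rho=\|p-p'\|$. By Lemma \ref{norm}, $G(p,y')\le Ch\rho$. By Lemma \ref{quad}, the function
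\[
m=(G(\cdot,y')-G(\cdot,y))/h
\]
is $O(\rho)$ on $K(y',h\rho)$ and $O(1)$ on $K(y',h)$. In the $y'$-chart normalized by the latter set, $m$ is bounded in $C^2$, by the proof of Lemma \ref{norm}. By \eqref{dil}, the former set contains the latter shrunk towards $p'$ by the factor $r=c\rho^{1-\gamma}$. Hence $|Dm(p')|\le C(\rho/r+r)\le C\rho^\gamma$. By Lemma \ref{norm}(ii) this also holds in our coordinates. Since $F(p)-F(p')=Dm(p')+O(\rho)$, the H\"older bound follows.

Let $V_1=\tr w/h$ in normalized coordinates. Then $V_1\le\dv F+C$ and $|D\varphi|\le V_1^{1/2}|\nabla\varphi|$. Extend $F$ with a comparable $C^\gamma$ norm, and let $F_r$ be its mollification at scale $r\le1$. Integrate $\varphi^2\dv(F-F_r)$ by parts, and use the $W^{1,1}$ trace inequality on the normalized convex set $K_h$. This gives
\[
\int_{K_h}V_1\varphi^2\le Cr^\gamma\int_{K_h}|\varphi|V_1^{1/2}|\nabla\varphi|+Cr^{-1}\int_{K_h}\varphi^2 .
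\]
Young's inequality yields \eqref{hardy} for $V_1$.

By \eqref{wstar}, $T$ is an isometry from $w$ to $w^*$. So the dual argument on $K^*_{Ch}\supset T(K_h)$ gives \eqref{hardy} for $V_2=(\tr w^*/h)\circ T$. Put $V=1+V_1+V_2$. Its integral is bounded by \eqref{trace} and its dual. The $W^{1,1}$ Poincar\'e inequality gives \eqref{poinc}. The $W^{1,1}$ Sobolev inequality for $\varphi^2$, together with \eqref{hardy}, gives \eqref{sob}.

Finally, $hD\psi=B_p(p,Tp)=\la\cdot,\eta\ra$, where $\|\eta\|^*\le C$ by the dual of Lemma \ref{norm}(ii). So $|\nabla\psi|^2=w^*(\eta,\eta)/h\le CV_2$.
\end{proof}

\begin{proposition}\label{holder}
Suppose that $|\dot u|\le\Lambda$ on $X\times[t_0-t',t_0]$. Then, on this set,
\[
|\dot u(x,t)-\dot u(x_0,t_0)|\le C(|x-x_0|+|t-t_0|)^{\alpha'}\qquad(x_0\in X),
\]
where $C$ and $\alpha'>0$ depend only on $\Lambda,t'$ and the data.
\end{proposition}

\begin{proof}
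Let $y_0$ be the image of $x_0$ at time $t_0$. For small $h$ put $\tau=(t-t_0)/h\in[-1,0]$, and use the notation of Lemma \ref{func} at each time. By Lemma \ref{adm}, $|\psi_\tau|\le2\Lambda$. So the volumes $|K_h|$ at these times are comparable, and we normalize all integrals by the one at $t_0$. For a small constant $\tau_0$ set
\[
Q_r=\{(x,\tau):\ \tau\le0,\ \max(\psi,-\tau/\tau_0)\le r\}.
\]
After an affine change of $U$, assume $\min_{Q_1}U=0$ and $\max_{Q_1}U=1$. With $U_k=(U-k)_+$, equation \eqref{heat} gives
\begin{equation}\label{energy}
\frac12\frac d{d\tau}\int\zeta^2U_k^2+\int|\nabla(\zeta U_k)|^2=\int(|\nabla\zeta|^2+\zeta\zeta_\tau)U_k^2 .
\end{equation}

\emph{Step 1.} Take $\zeta=(\frac12-\psi)_+$, so that $\int\zeta^2\ge c$. Replacing $U$ by $1-U$ if necessary, assume $\int\zeta^2U^2\le\frac12\int\zeta^2$ at $\tau=-\tau_0$. The right side of \eqref{energy} and the derivative of $\int\zeta^2$ are bounded. So we can fix $\tau_0$ such that $\int\zeta^2U^2\le\frac23\int\zeta^2$ on $[-\tau_0,0]$. At each of these times, $U\le\frac9{10}$ on a fixed fraction of $K_{h/2}$.

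Let $Q'=\{\psi\le\frac12,\ -\tau_0\le\tau\le0\}$ and $k_j=1-2^{-j}$, $j\ge4$. Taking $\zeta=\min(1,2(1-\psi)_+)$ in \eqref{energy} gives $\iint_{Q'}|\nabla U_{k_j}|^2\le C4^{-j}$. Apply \eqref{poinc} to $\min(U_{k_j},k_{j+1}-k_j)$ and integrate in time. We obtain
\[
\Big(\iint_{Q'\cap\{U>k_{j+1}\}}1\Big)^2\le C\iint_{Q'\cap\{k_j<U<k_{j+1}\}}V .
\]
The sum over $j$ of the right sides is bounded. Hence $Q'\cap\{U>k_j\}$ has measure at most $Cj^{-1/2}$.

\emph{Step 2.} Let $\frac14\le r<R\le\frac12$ and $E(r)=\iint_{Q_r}VU_k^2$. Let $\zeta$ be a cutoff between $Q_r$ and $Q_R$ which is a function of $\max(\psi,-\tau/\tau_0)$. By \eqref{energy},
\begin{equation}\label{cacc}
\sup_\tau\int\zeta^2U_k^2+\iint|\nabla(\zeta U_k)|^2\le C(R-r)^{-2}E(R).
\end{equation}
By \eqref{hardy} with $\eps=c(R-r)^2$,
\[
E(r)\le\tfrac12E(R)+C(R-r)^{-2N}\iint_{Q_R}U_k^2 .
\]
The standard iteration over intermediate radii removes the term $\frac12E(R)$. Together with \eqref{cacc}, \eqref{sob} and H\"older's inequality, this gives
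\[
\Big(\iint_{Q_r}U_k^{2+2/n}\Big)^{\frac n{n+1}}\le C(R-r)^{-2N-2}\iint_{Q_R}U_k^2 .
\]
Use the radii $\frac14+2^{-i-2}$ and the levels $k+\ell(1-2^{-i})$. The corresponding integrals of the squared truncations, divided by $\ell^2$, satisfy $I_{i+1}\le C^{i+1}I_i^{1+1/(n+1)}$. They tend to $0$ if $I_0\le c$. Hence
\[
\sup_{Q_{1/4}}U_k^2\le C\iint_{Q_{1/2}}U_k^2.
\]

Take $k=k_j$ with $j$ large and fixed. The two steps give $U\le1-2^{-j-1}$ on $Q_{1/4}$. This set is the set $Q_1$ for the height $h/4$, so the oscillation decays geometrically. Since $Q_1$ contains all points with $t\le t_0$ and $|x-x_0|+|t-t_0|\le ch$, the proposition follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t1}.}

\emph{Part 1: Smooth admissible initial data.} Let $t'>0$. By Lemma \ref{udot} and Proposition \ref{holder}, $\dot u$ has a uniform H\"older bound for $t\ge t'$. At each such time, $u$ solves \eqref{ell} with the densities $Uf$ and $g$. Theorem \ref{t2} gives a uniform bound for $Du$ in $C^{1,\alpha'}(X)$, and $w\ge cI$. As $u$ is Lipschitz in $t$, interpolation shows that $D^2u$ is H\"older continuous in $t$ as well.

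The problem is thus uniformly parabolic and uniformly oblique, with H\"older coefficients. The Schauder estimates \cite{Li}, applied to difference quotients, bound all derivatives of $u$ for $t\ge2t'$. The bounds depend only on $t'$ and the data. By Proposition \ref{short}, the solution exists for all time.

\emph{Part 2: General initial data.} Let $u_0$ be $c$-convex. The map $T_{u_0}$ is defined almost everywhere and is optimal from $f\,dx$ to its image measure $\mu$ on $Y$. Choose smooth positive densities $g_j$ of the same mass which converge weakly to $\mu$. Theorem \ref{t2} for $(f,g_j)$ gives smooth admissible potentials $u_0^j$, which we normalize to agree with $u_0$ at one point. Any uniform subsequential limit is a Kantorovich potential for $(f\,dx,\mu)$, so its gradient equals $Du_0$ almost everywhere. Hence $u_0^j\to u_0$ uniformly.

By Lemma \ref{comp}, the flows starting from $u_0^j$ converge uniformly on $X\times[0,\infty)$. By Part 1 they converge smoothly for $t>0$, and the limit is admissible. It is the required solution. Uniqueness follows from Lemma \ref{comp} and continuity at $t=0$.

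\emph{Part 3: Convergence.} We have $\int(U-1)f=0$, and $w^{-1}\ge cI$ for $t\ge1$. By \eqref{heat} and the Poincar\'e inequality, $\int(U-1)^2f$ decays exponentially. Interpolation with the bounds of Part 1 gives $\|\dot u\|_{C^k(X)}\le C_ke^{-\lambda t}$. Integration in $t$ gives the stated convergence, and the limit solves \eqref{ell}.

\emph{Part 4: Necessity.} This part follows Loeper's argument \cite{Lo}. Assume only \eqref{A12} and solvability for all $c$-convex data. Then every $c$-convex function is a uniform limit of admissible functions. Fix $x_0\in\Omega$ and distinct $y_0,y_1\in Y$. Put
\[
m_i=b(\cdot,y_i)-b(x_0,y_i),\qquad P_s=(1-s)Dm_0(x_0)+sDm_1(x_0).
\]
Let $u^j$ be admissible functions converging to $u_0=\max(m_0,m_1)$.

The function $u_0-P_s\cdot x+C|x-x_0|^2$ has a strict local minimum at $x_0$. So there are $x_j\to x_0$ with $Du^j(x_j)\to P_s$. A limit $y_s\in Y$ of $T_{u^j}x_j$ satisfies $b_x(x_0,y_s)=P_s$. Thus $b_x(x_0,Y)$ is convex, and by continuity this holds for all $x_0\in X$.

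Lemma \ref{adm} now applies to $u^j$. In the limit it gives $b(\cdot,y_s)-b(x_0,y_s)\le u_0$. On the hypersurface $\{m_0=m_1\}$ the right side equals $(1-s)m_0+sm_1$. Comparing second derivatives at $x_0$, we find
\[
\cA(x_0,P_s)(\xi,\xi)\le(1-s)\cA(x_0,P_0)(\xi,\xi)+s\cA(x_0,P_1)(\xi,\xi)\quad\text{for }\xi\perp P_1-P_0 .
\]
This implies \eqref{A3}. Finally, conjugation is continuous in the uniform norm and preserves admissibility. So the dual argument shows that $b_y(X,y)$ is convex. \qed

\section{Applications to special Lagrangian diffeomorphisms}

Let $f,g$ be smooth and positive, with equal mass. Equip $X\times Y$ with the symplectic form $b_{i,k}\,dx^i\wedge dy^k$ and the metric
\begin{equation}\label{kmw}
\Big(\frac{f(x)g(y)}{|\det b_{xy}|}\Big)^{1/n}b_{i,k}\,dx^i\,dy^k .
\end{equation}
Orient $Y$ by means of $b_{xy}$. By \cite{KMW}, the graph of a smooth optimal diffeomorphism is spacelike, Lagrangian and calibrated by $\frac12(f\,dx+g\,dy)$. Such a graph is called special Lagrangian, and its mean curvature vanishes. Theorems \ref{t1} and \ref{t2} therefore give the following curved counterpart of the results of \cite{BW,HY}.

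\begin{corollary}
Let $\Omega,\Omega^*$ be smooth, and assume \eqref{C} and \eqref{A3}. Then there is a smooth diffeomorphism $T:\overline\Omega\to\overline{\Omega^*}$ whose graph is special Lagrangian for \eqref{kmw}. For every $c$-convex $u_0$, the graphs of $T_{u(\cdot,t)}$ converge to it smoothly and exponentially.
\end{corollary}

For $b=x\cdot y$, Theorem \ref{t1} solves $u_t=\log\det D^2u$ with $Du(\Omega)=\Omega^*$ on arbitrary smooth bounded convex domains. The initial function may be any convex function with gradient in $\overline{\Omega^*}$, even an affine one.

For $b=-\frac12\dist^2$ on a product of two or more round spheres, away from the cut locus, \eqref{A3} holds and (A3s) fails \cite{KM2}. Both theorems apply to all mutually $c$-convex domains of the stated regularity whose closures contain no pair of cut points.

\end{document}
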